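\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\dist}{\mathrm{dist}}

\title{Fixed point formulas for Hamiltonian pseudo-rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Floquet multipliers of a non-degenerate pseudo-rotation of any closed monotone symplectic manifold satisfy the relations found by Kosniowski and Hattori for the weights of a torus action. We use this to characterize, by a condition at a single fixed point, the pseudo-rotations whose iterates return to the identity in the spectral norm. The condition holds for every pseudo-rotation of a quadric or of a monotone product of two-spheres. The proofs rest on the fact that the quantum Steenrod square determines the spectral invariants of $\varphi^{2k}$ from those of $\varphi^k$.
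\end{abstract}

\tableofcontents

\section{Introduction}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed connected symplectic manifold $(M,\omega)$ of dimension $2n>0$, and let $\F=\Z/2$. Throughout the paper:
\begin{itemize}
\item $M$ is monotone, with $[\omega]=c_1\neq 0$ on $\pi_2(M)$. Its minimal Chern number is $N$.
\item The contractible fixed points of $\varphi^k$ are non-degenerate for every $k\geq 1$.
\item For every $k\geq 1$, their number is $\dim H^*(M;\F)$.
\end{itemize}
Such a map is called a pseudo-rotation. A generic element of a Hamiltonian torus action with isolated fixed points is an example. Other examples are ergodic, see \cite{LRS}.

For a torus action, the weights at different fixed points are strongly related. Each weight occurs as often as its negative \cite{Hat}. The number of fixed points with a given number of negative weights does not depend on the chamber that defines the signs \cite{AH,Kos}, and the same holds on each isotropy submanifold.

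It is expected that the fixed point data of a pseudo-rotation is that of a torus action. Ginzburg and G\"urel state this as a conjecture for $\mathbb{CP}^n$ in \cite{GG2} and prove it in several cases. They also prove in \cite{GG1} that pseudo-rotations of $\mathbb{CP}^n$ are $\gamma$-rigid, which means that
$$
\liminf_{k\to\infty}\gamma(\varphi^k)=0,
$$
where $\gamma$ is the spectral norm. These arguments depend on the special form of the quantum cohomology of $\mathbb{CP}^n$. This leaves two questions for other manifolds: whether the relations above hold, and which pseudo-rotations are $\gamma$-rigid.

The Floquet multipliers of $\varphi$ determine a compact torus $\bT$. It is not known to act on $M$, but each fixed point $x$ has a set of $\bT$-weights. A chamber $\sigma$ in the Lie algebra of $\bT$ then gives $x$ a formal Morse index $\ind_\sigma(x)$. Theorem \ref{main} answers the first question affirmatively for every monotone $M$. Its simplest consequence is that
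$$
P_\varphi(y)=\sum_x y^{\ind_\sigma(x)}
$$
does not depend on $\sigma$. It also gives the formulas that would come from isotropy submanifolds.

Theorem \ref{crit} concerns the second question. It states that
$$
\varphi \text{ is $\gamma$-rigid}\iff P_\varphi(0)\neq 0\iff P_\varphi \text{ is the Poincar\'e polynomial of } M.
$$
The middle condition says that one fixed point is elliptic and has no resonance with nonnegative coefficients. In Theorem \ref{cases} we verify it for all pseudo-rotations of $(S^2)^n$ and of manifolds with $N\geq n$.

Section \ref{basic} introduces the torus and the age of a fixed point. Section \ref{spec} collects what we need about spectral invariants. In section \ref{steen} we show that the spectral invariants of $\varphi^{2k}$ are a $2$-Lipschitz function of those of $\varphi^k$. The main theorems are proved in sections \ref{formulas} and \ref{rec}, and section \ref{example} works out the case of the two-sphere.

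We end with remarks on earlier work and on the scope of the results. Quantum Steenrod squares were applied to pseudo-rotations by Shelukhin \cite{Sh} and by \c{C}ineli, Ginzburg and G\"urel \cite{CGG2}, using results of Seidel \cite{Sei2} and Wilkins \cite{W1,W2}. They obtain uniruledness of $M$, which \cite{BSWX} extends to all primes and all closed manifolds. We use the same Floer-theoretic input. The idea of spreading information from a short interval by repeated multiplication by a prime appears for Reeb flows in \cite{CGG3}. Our doubling formula is analogous to the Higgs--de Rham flow of \cite{LSZ}. Pseudo-rotations obtained by the Anosov--Katok method are known to be $\gamma$-rigid, see \cite{JS,CS}; we do not assume that $\varphi$ arises in this way.

We do not prove that the fixed point data comes from an actual torus action. Nor do we prove that $P_\varphi(0)\neq0$ outside the cases of Theorem \ref{cases}.

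\section{Basic properties of \texorpdfstring{$\varphi$}{phi}}\label{basic}
\subsection{Floquet exponents}
Fix a $1$-periodic Hamiltonian $H$ generating $\varphi$. For $k\in\Z$, we generate $\varphi^k$ by $kH(kt,\cdot)$. Let $X$ be the set of contractible fixed points of $\varphi$. It is also the set of contractible fixed points of $\varphi^k$ for each $k\neq0$.

A capped orbit $\bar x$ has an action $\mathcal A(\bar x)$, a Conley--Zehnder index $\mu(\bar x)$ and a mean index $\hat\mu(\bar x)$. In our conventions the Floer differential decreases both action and index, and the unit of quantum cohomology has index $n$. A recapping that adds $j$ to the action adds $2j$ to both indices. So the augmented action
$$
\lambda(x)=\mathcal A(\bar x)-\tfrac12\hat\mu(\bar x)
$$
does not depend on the capping. We write $X_\lambda$ for the set of points with augmented action $\lambda$.

Suppose $d\varphi_x$ has $2e(x)$ eigenvalues on the unit circle. The Krein form selects half of them, which we write as $\exp(2\pi i\theta_j(x))$ for $1\leq j\leq e(x)$. We call the numbers $\theta_j(x)\in\R/\Z$ the Floquet exponents. They are irrational by non-degeneracy. We choose the sign of the Krein form so that the iteration formula for the index \cite{SZ,Long} reads
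\begin{equation}\label{iter}
\mu(\bar x^k)=k\hat\mu(\bar x)+n-2\alpha_k(x),\qquad
\alpha_k(x)=\frac{n-e(x)}2+\sum_{j=1}^{e(x)}\{k\theta_j(x)\}
\end{equation}
for $k\neq0$. Here $\{\cdot\}$ is the fractional part. Note that
$$
0<\alpha_k(x)<n,\qquad \alpha_{-k}(x)=n-\alpha_k(x).
$$

\subsection{Torus and weights}
Collect the exponents of all the fixed points into one vector $\theta\in(\R/\Z)^m$, where $m=\sum_x e(x)$. Let $\bT$ be the identity component of the closure of $\Z\theta$. We give its Lie algebra $\ft\subset\R^m$ the maximum norm.

The coordinates of $\R^m$ restrict to linear forms $w_{x,j}$ on $\ft$, which we call the weights at $x$. They are nonzero because the exponents are irrational. We put $w_x=\sum_j w_{x,j}$.

Replacing $\varphi$ by a positive iterate does not change $\bT$, the weights, or the partition of $X$ into the sets $X_\lambda$. After such a replacement we may assume that
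\begin{equation}\label{conn}
\text{the positive multiples of $\theta$ form a dense subset of $\bT$.}
\end{equation}

\subsection{Walls and chambers}
The hyperplanes $w_{x,j}=a$ with $a\in\Z$ are called walls. A point of $\ft$ is generic if it lies on no wall.

\begin{Definition}
The age of $x$ at $\xi\in\ft$ is
$$
\alpha_\xi(x)=\frac{n-e(x)}2+\sum_j\{w_{x,j}(\xi)\}.
$$
A vector $\sigma\in\ft$ is regular if no weight vanishes on it. The index of $x$ with respect to a regular $\sigma$ is
$$
\ind_\sigma(x)=n-e(x)+2\,\#\{j\mid w_{x,j}(\sigma)<0\}.
$$
\end{Definition}

If $k\neq0$ and $k\theta\equiv\xi$ modulo $\Z^m$, then $\xi$ is generic and $\alpha_k(x)=\alpha_\xi(x)$. We have $\ind_{-\sigma}(x)=2n-\ind_\sigma(x)$. For regular $\xi$ with $\|\xi\|<1$,
\begin{equation}\label{small}
\alpha_\xi(x)=\tfrac12\ind_\xi(x)+w_x(\xi).
\end{equation}

\section{Spectral invariants}\label{spec}
\subsection{Filtrations}
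Let $\Gamma$ be a totally ordered abelian group. A basis $v_1,\dots,v_r$ of an $\F$-vector space, together with elements $g_1,\dots,g_r\in\Gamma$, defines a function on nonzero vectors by
$$
c\Big(\sum_{i\in I}v_i\Big)=\max_{i\in I}g_i.
$$
We set $c(0)=-\infty$ and call $c$ a filtration. Its spectrum is the list of the $g_i$ in increasing order.

The $i$th term of the spectrum is the minimum, over all $i$-dimensional subspaces, of the maximum of $c$ on the subspace. So if two filtrations differ by at most $\epsilon$ on every nonzero vector, their spectra differ termwise by at most $\epsilon$.

\subsection{Floer homology}
We enlarge the Novikov ring to $\F[t^{\pm1}]$, where $t$ raises the index by $1$ and the action by $1/2$. Setting $t=1$ identifies the index $n$ part of quantum cohomology with
$$
V=H^*(M;\F).
$$
The quantum product makes $V$ a commutative ring with finitely many elements. The Poincar\'e pairing satisfies $\langle uv,v'\rangle=\langle u,vv'\rangle$.

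For $k\neq0$ the Floer differential of $\varphi^k$ vanishes, since $|X|=\dim V$. Each $x\in X$ gives one generator of index $n$. The PSS isomorphism \cite{PSS} identifies these generators with a basis $v_k(x)$ of $V$. By (\ref{iter}), the spectral invariant of $kH(kt,\cdot)$ is the filtration $c_k$ defined by this basis and the values
$$
c_k(x):=c_k(v_k(x))=k\lambda(x)+\alpha_k(x).
$$
A change of auxiliary data changes $v_k(x)$ only by terms of strictly smaller filtration. We fix one choice for each $k>0$ and use the dual choice for $-k$. For $k=0$, the value $c_0(v)$ is half of the largest cohomological degree occurring in $v$.

We use the following known facts.

\begin{Proposition}\label{facts}\leavevmode
\begin{enumerate}
\item[(a)] (\cite{Oh}) For all $k,l\in\Z$, we have $c_{k+l}(uv)\leq c_k(u)+c_l(v)$.
\item[(b)] (\cite{EP}) The bases $v_k(x)$ and $v_{-k}(x)$ are dual for the Poincar\'e pairing.
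\item[(c)] (\cite{CGG1}) If $k,l\geq1$ and $\alpha_k(x)+\alpha_l(x)=\alpha_{k+l}(x)$, then
$$
c_{k+l}\big(v_k(x)v_l(x)-v_{k+l}(x)\big)<c_{k+l}(x).
$$
\item[(d)] (\cite{Oh,Sei1}) We have $\gamma(\varphi^k)\leq c_k(1)+c_{-k}(1)$. If $\gamma(\varphi^k)<\epsilon$, then $c_k(u)+c_{-k}(u^{-1})<\epsilon$ for some unit $u\in V$.
\end{enumerate}
\end{Proposition}

The hypothesis of (c) is equivalent to $\mu(\bar x^k)+\mu(\bar x^l)-\mu(\bar x^{k+l})=n$. In the language of \cite{CGG1}, the partition $k+l$ is extremal. The unit in (d) is a Seidel element. It appears because $\gamma$ is an infimum over all Hamiltonians generating the map.

\subsection{Separating the augmented actions}
We do not know in advance that $\lambda$ is constant. To compare different iterates, we record it separately. Fix $k_0\geq1$ such that $k_0|\lambda(x)-\lambda(x')|\geq n$ whenever $\lambda(x)\neq\lambda(x')$.

\begin{Definition}
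For $k\geq k_0$, let $b_k=(b_k',b_k'')$ be the filtration, with values in $\R^2$ ordered lexicographically, defined by the basis $v_k(x)$ and the values $(\lambda(x),\alpha_k(x))$. If $b_k'=b_l'$, we put
$$
\dist(b_k,b_l)=\max_{v\neq0}|b_k''(v)-b_l''(v)|.
$$
Otherwise the distance is infinite.
\end{Definition}

The choice of $k_0$ ensures that $c_k=kb_k'+b_k''$ for $k\geq k_0$.

\section{Quantum Steenrod square}\label{steen}
\subsection{Equivariant pair of pants}
Let $h$ be the generator of $H^1(B\Z/2;\F)$. At $t=1$, the quantum Steenrod square of \cite{W1} is an $\F$-linear map $S:V\to V[h]$. We extend it linearly over $\F[h]$. It depends only on $(M,\omega)$. For $v$ of cohomological degree $j$,
\begin{equation}\label{QS}
S(v)=\sum_i h^{j-i}\mathrm{Sq}^i(v)+\big(\text{terms } h^iv' \text{ with } i+\deg v'<2j\big).
\end{equation}

For $k\neq0$, define the integers
$$
m_k(x)=\mu(\bar x^{2k})-2\mu(\bar x^k)+n=4\alpha_k(x)-2\alpha_{2k}(x).
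$$
They satisfy $m_{-k}(x)=2n-m_k(x)$. Let $\F[h]^X$ be the free $\F[h]$-module with basis $X$.

\begin{Theorem}[\cite{Sei2,W2}, see also \cite{Sh,CGG2}]\label{pants}
For each $k\neq0$ there is an $\F[h]$-linear map $B_k:V[h]\to\F[h]^X$ such that $B_k(v_{2k}(x))\equiv x$ modulo $h$ and
\begin{equation}\label{lead}
B_kS(v_k(x))=h^{m_k(x)}x+\Big(\text{terms } h^ix' \text{ with } c_{2k}(x')+\frac i2<2c_k(x)\Big).
\end{equation}
\end{Theorem}

The references use cohomological conventions, so we explain the translation. The map $B_k$ is the $\Z/2$-equivariant PSS map of $\varphi^{2k}$. It is onto after $h$-adic completion, because it is an isomorphism modulo $h$. Hence the equivariant differential vanishes.

In total index $n$, the term $h^ix'$ stands for a generator of action $c_{2k}(x')+i/2$. The PSS map raises action by a bounded amount, so $B_k$ is polynomial in $h$.

By Wilkins' theorem, the left side of (\ref{lead}) is the equivariant pair-of-pants square of the generator given by $x$. By Seidel's theorem, this square is $h^{m_k(x)}$ times the doubled orbit, plus terms of strictly smaller action. The displayed leading term has action exactly $2c_k(x)$.

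\subsection{Determinants}
\begin{Lemma}\label{det}
The map $S$ is invertible over $\F(h)$, and $B_k$ is invertible over $\F[h]$. For all $k\neq0$,
\begin{equation}\label{sum}
\sum_{x\in X}\alpha_k(x)=\frac{n|X|}2.
\end{equation}
\end{Lemma}
\begin{proof}
Use a homogeneous basis of $V$. By (\ref{QS}), a matrix entry of $S$ from degree $j$ to degree $j'$ has $h$-degree at most $2j-j'$. The coefficients of $h^{2j-j'}$ form the matrix of the total Steenrod square, which is unipotent. By Poincar\'e duality,
$$
\deg\det S=\sum_j j\dim H^j(M;\F)=n|X|.
$$

By (\ref{lead}), the entry of $B_kS$ from $v_k(x)$ to $x'$ has degree at most $4c_k(x)-2c_{2k}(x')$, with equality exactly when $x'=x$. So $\deg\det (B_kS)=\sum_xm_k(x)$, and
$$
\deg\det B_k=\sum_x(m_k(x)-n).
$$
The left side is nonnegative, and the right side changes sign when $k$ is replaced by $-k$. Both are therefore zero, and $B_k$ is invertible.

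Put $D_k=\sum_x(\alpha_k(x)-n/2)$. We have just shown that $D_{2k}=2D_k$. Since $D_k$ is bounded, it vanishes.
\end{proof}

This already gives Hattori's relation.

\begin{Corollary}
The multiset of all Floquet exponents of $\varphi$ is invariant under change of sign.
\end{Corollary}
\begin{proof}
Let $K$ be the closure of $\Z\theta$. The exponents correspond to characters $\chi_i(\tau)=\exp(2\pi i\tau_i)$ of $K$, each with nonzero differential. By (\ref{sum}), the function $\sum_i(\{\tau_i\}-1/2)$ vanishes on a dense subset of $K$. It is continuous outside a closed null set, so it vanishes almost everywhere.

Let $\nu(\chi)$ be the multiplicity of $\chi$ among the $\chi_i$, minus that of $\chi^{-1}$. The Fourier series of the fractional part gives
$$
\sum_{l\geq1}\frac1l\sum_{\chi^l=\psi}\nu(\chi)=0
$$
for every character $\psi$. If $\nu\neq0$, choose $\psi$ in its support whose differential has the smallest norm. Only $l=1$ contributes, so $\nu(\psi)=0$, a contradiction.
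\end{proof}

\subsection{Doubling}
For $k\geq k_0$, define a function on $V\otimes\F((h^{-1}))$ by
$$
\widetilde b_k\Big(\sum_ih^iu_i\Big)=\max_{u_i\neq0}\Big(b_k'(u_i),\,2b_k''(u_i)+\frac i2\Big).
$$
It depends only on the filtration $b_k$, and not on the basis used to define it.

\begin{Proposition}\label{double}
For $k\geq k_0$ and nonzero $v\in V$,
$$
b_{2k}(v)=\min\big\{\widetilde b_k(S^{-1}f)\ \big|\ f\in V[h],\ f(0)=v\big\}.
$$
\end{Proposition}
\begin{proof}
For an element of $\F((h^{-1}))^X$, let $\beta$ be the maximum over its monomials of
$$
\beta(h^ix)=\Big(\lambda(x),\,\alpha_{2k}(x)+\frac i2\Big).
$$
The leading term of (\ref{lead}) has $\beta$-value $(\lambda(x),2\alpha_k(x))=\widetilde b_k(v_k(x))$. Any other term $h^ix'$ has $i\geq0$ and
$$
2k\lambda(x')+\alpha_{2k}(x')+\frac i2<2k\lambda(x)+2\alpha_k(x).
$$
The choice of $k_0$ excludes $\lambda(x')>\lambda(x)$. So this term has strictly smaller $\beta$-value.

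The leading terms of the elements $B_kS(h^iv_k(x))$ are distinct monomials, so they cannot cancel. Hence $\beta(B_kSu)=\widetilde b_k(u)$ for all $u$. In other words,
$$
\widetilde b_k(S^{-1}f)=\beta(B_kf).
$$

Write $v=\sum_{x\in I}v_{2k}(x)$. By Lemma \ref{det}, as $f$ runs over the polynomials with $f(0)=v$, the element $B_kf$ runs over all polynomials with constant term $\sum_{x\in I}x$. The constant polynomial minimizes $\beta$ among them, and its value is $b_{2k}(v)$.
\end{proof}

The map $S$ in this formula is the same for every $k$. Therefore:

\begin{Corollary}\label{lip}
For $k,l\geq k_0$, we have $\dist(b_{2k},b_{2l})\leq2\,\dist(b_k,b_l)$.
\end{Corollary}

\section{Fixed point formulas}\label{formulas}
\subsection{Coherent families of iterates}
Two iterates with nearby Floquet exponents are not known to have nearby spectral invariants. We now show that there are large families of iterates that do.

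\begin{Proposition}\label{family}
Assume (\ref{conn}). For every $R>0$ there is a dense subset $D$ of the ball $\{\|\xi\|<R\}\subset\ft$, and integers $k(\xi)\geq k_0$ for $\xi\in D$, such that
$$
k(\xi)\theta\equiv\xi \pmod{\Z^m},\qquad
\dist\big(b_{k(\xi)},b_{k(\eta)}\big)\leq n\|\xi-\eta\|
$$
for all $\xi,\eta\in D$.
\end{Proposition}
\begin{proof}
Since $V$ is a finite set, there are finitely many maps $v:X\to V$. For each of them, let
$$
K_v=\{k\geq k_0\mid v_k(x)=v(x)\text{ for all }x\}.
$$
The closures of the finitely many sets $K_v\theta$ cover $\bT$, so one of them has nonempty interior. For this $v$, choose an open ball $U\subset\ft$ that meets no wall and in which
$$
D_0=\{\xi\in U\mid \xi\equiv k\theta\text{ for some }k\in K_v\}
$$
is dense. For $\xi\in D_0$, let $l(\xi)\in K_v$ be such an integer.

On $U$, the age of $x$ is an affine function with linear part $w_x$. The filtrations $b_{l(\xi)}$ are all defined by the same basis. So for $\xi,\eta\in D_0$,
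$$
\dist\big(b_{l(\xi)},b_{l(\eta)}\big)\leq\max_x|w_x(\xi-\eta)|\leq n\|\xi-\eta\|.
$$
Applying Corollary \ref{lip} $j$ times gives
$$
\dist\big(b_{2^jl(\xi)},b_{2^jl(\eta)}\big)\leq n\|2^j\xi-2^j\eta\|.
$$
Thus the same Lipschitz constant works on $2^jD_0$, which is dense in $2^jU$.

The lattice $\ft\cap\Z^m$ is cocompact in $\ft$. For large $j$, the ball $2^jU$ therefore contains the ball of radius $R$ about a lattice point. Translating this point to the origin gives $D$ and the integers $k(\xi)$.
\end{proof}

\subsection{Continuity of the ages}
The age of a single fixed point can jump across a wall. Our first main theorem says that these jumps only permute the ages.

\begin{Theorem}\label{main}
Let $\varphi$ be a pseudo-rotation of a closed monotone symplectic manifold, and fix a value $\lambda$ of the augmented action. For generic $\xi\in\ft$, let
$$
a_1(\xi)\leq\dots\leq a_r(\xi)
$$
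be the ages $\alpha_\xi(x)$ of the points $x\in X_\lambda$. Then each $a_i$ extends to an $n$-Lipschitz function on $\ft$.
\end{Theorem}
\begin{proof}
We may assume (\ref{conn}). Take $R$ and $D$ as in Proposition \ref{family}. For $\xi\in D$, the spectrum of $b_{k(\xi)}$ consists of the pairs $(\lambda(x),\alpha_\xi(x))$. Nearby filtrations have nearby spectra, so
$$
|a_i(\xi)-a_i(\eta)|\leq n\|\xi-\eta\|
$$
for $\xi,\eta\in D$. The functions $a_i$ are continuous at generic points. So the inequality holds for all generic $\xi$ and $\eta$ of norm less than $R$. Since $R$ is arbitrary, the theorem follows.
\end{proof}

\begin{Corollary}\label{kos}
For every $\tau\in\ft$ and every $\lambda$, the sum
$$
\sum_{x\in X_\lambda}y^{\,2\alpha_\tau(x)+2\#\{j\,\mid\, w_{x,j}(\tau)\in\Z,\ w_{x,j}(\sigma)<0\}}
$$
is independent of the regular vector $\sigma$. In particular,
$$
P_\varphi(y)=\sum_{x\in X}y^{\ind_\sigma(x)}
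$$
is independent of $\sigma$ and satisfies $P_\varphi(y)=y^{2n}P_\varphi(y^{-1})$.
\end{Corollary}
\begin{proof}
The exponent is the limit of $2\alpha_{\tau+\epsilon\sigma}(x)$ as $\epsilon\to0^+$. By Theorem \ref{main}, the multiset of these limits depends only on $\tau$. For the second statement take $\tau=0$, and compare $\sigma$ with $-\sigma$.
\end{proof}

For a torus action, the age at $\tau$ is constant on each component of the fixed locus of $\exp(\tau)$. The first sum then adds up Kosniowski's formulas for these components, each shifted by its age.

\subsection{Moment graph}
Suppose a Hamiltonian torus action has pairwise non-proportional weights at each fixed point. Its invariant two-spheres form a graph, and along each edge the sum of the weights changes by a multiple of the weight of that edge. Pseudo-rotations have the same structure.

\begin{Corollary}
Suppose that no two weights at the same fixed point are proportional. Then for each weight $w$ there is a bijection $x\mapsto x'$, from the points having the weight $w$ to the points having the weight $-w$, such that $w_x-w_{x'}\in\R w$.
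\end{Corollary}
\begin{proof}
For $j\neq0$, let $E_j$ be the multiset of restrictions $w_x|_{\ker w}$, taken over the points having the weight $jw$. We must show that $E_1=E_{-1}$.

Fix $l\geq1$, and take a small open ball in the hyperplane $lw=1$ that meets no other wall. The weights that are integers on it are those of the form $jw$ with $l\mid j$. When $w$ increases across the ball, the age of a point with such a weight falls from $\alpha_\tau(x)+1$ to $\alpha_\tau(x)$ if $j>0$, and rises from $\alpha_\tau(x)$ to $\alpha_\tau(x)+1$ if $j<0$. By Theorem \ref{main},
$$
(y-1)\sum_{x:\ j>0}y^{\alpha_\tau(x)}=(y-1)\sum_{x:\ j<0}y^{\alpha_\tau(x)}
$$
for every $\tau$ in the ball.

The exponents are affine functions of $\tau$ with linear parts $w_x|_{\ker w}$. A ball is not a finite union of proper affine subspaces, so one matching of the exponents works for all $\tau$. Hence
$$
E_l+E_{2l}+\cdots=E_{-l}+E_{-2l}+\cdots
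$$
as multisets. Downward induction on $l$ gives $E_l=E_{-l}$ for all $l$.
\end{proof}

\section{Recurrence in the spectral norm}\label{rec}
\subsection{A criterion}
\begin{Theorem}\label{crit}
For a pseudo-rotation $\varphi$ of a closed monotone symplectic manifold, the following are equivalent:
\begin{enumerate}
\item[(i)] $\liminf_{k\to\infty}\gamma(\varphi^k)=0$.
\item[(ii)] Some $x\in X$ has $e(x)=n$ and $\sum_jr_j\theta_j(x)\neq0$ in $\R/\Z$ for every nonzero vector $(r_j)$ of nonnegative integers.
\item[(iii)] $P_\varphi(0)\neq0$.
\item[(iv)] $P_\varphi(y)=\sum_jy^j\dim H^j(M;\F)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
We start with an observation. Suppose that $u$ is a unit with $c_k(u)+c_{-k}(u^{-1})<\epsilon$. Proposition \ref{facts}(a), applied to the products $u\cdot v$ and $u^{-1}\cdot uv$, gives
\begin{equation}\label{unit}
-\epsilon<c_k(uv)-c_k(u)-c_0(v)\leq0
\end{equation}
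for all $v\neq0$. So the spectrum of $c_k$ is within $\epsilon$ of the spectrum of $c_0$ shifted by $c_k(u)$. The spectrum of $c_0$ has diameter $n$. If $\epsilon<1$ and $k$ is large enough, this forces $\lambda$ to be constant on $X$.

(i) $\Rightarrow$ (ii). By Proposition \ref{facts}(d) and the observation, for each $\epsilon\in(0,1)$ there is a $k$ for which the numbers $\alpha_k(x)$ have diameter greater than $n-\epsilon$. They lie in $(0,n)$, so one of them is less than $\epsilon$. Since $X$ is finite, some $x$ has $\inf_k\alpha_k(x)=0$, and then $e(x)=n$.

If this point had a relation as in (ii), then $\sum_jr_j\{k\theta_j(x)\}$ would be a positive integer for every $k\geq1$. This would give $\alpha_k(x)\geq1/\max_jr_j$, which is impossible.

Conditions (ii)--(iv) do not change when $\varphi$ is replaced by a positive iterate, and (i) for an iterate implies (i) for $\varphi$. So from now on we assume (\ref{conn}).

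(ii) $\Rightarrow$ (iii). The weights at $x$ satisfy no nontrivial linear relation with nonnegative integer coefficients. They are rational forms, so the same holds with real coefficients. By Gordan's lemma, they are all positive on some regular $\sigma$. Then $\ind_\sigma(x)=0$.

(iii) $\Rightarrow$ (i) and (iv). Choose $x$ and $\sigma$ with $\ind_\sigma(x)=0$. Thus $e(x)=n$ and all the weights at $x$ are positive on $\sigma$. Fix $0<\epsilon<1/8$, and take $D$ from Proposition \ref{family} with $R=1$. Choose $\xi,\eta\in D$ of norm less than $\epsilon/(3n)$ with
$$
w_{x,j}(\xi)>0>w_{x,j}(\eta)\quad\text{for all }j.
$$
Put $k=k(\xi)$ and $l=k(\eta)$. There are infinitely many choices of $\eta$, and they give distinct values of $l$. So we may take $l>k$, and as large as we wish. Let
$$
u=v_k(x),\qquad u'=v_{-l}(x).
$$

We first show that $uu'\neq0$. By (\ref{small}),
$$
\alpha_k(x)=w_x(\xi),\qquad\alpha_{l-k}(x)=n+w_x(\eta-\xi),\qquad\alpha_l(x)=n+w_x(\eta).
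$$
So Proposition \ref{facts}(c) applies, and $v_l(x)$ occurs in $u\,v_{l-k}(x)$ with coefficient $1$. By Proposition \ref{facts}(b),
$$
\langle uu',v_{l-k}(x)\rangle=\langle u\,v_{l-k}(x),u'\rangle=1.
$$

Next we bound the filtration of $uu'$. We have $b_k(u)=(\lambda(x),w_x(\xi))$ and $\dist(b_k,b_l)\leq n\|\xi-\eta\|$. Therefore
$$
|c_l(u)-l\lambda(x)|<\epsilon.
$$
We also have $c_{-l}(u')=-l\lambda(x)-w_x(\eta)<-l\lambda(x)+\epsilon$. Hence
$$
c_0(uu')\leq c_l(u)+c_{-l}(u')<2\epsilon<\tfrac12.
$$
So $uu'$ is a nonzero element of $H^0(M;\F)$, that is, $uu'=1$.

Let $d$ be the order of the finite group $V^\times$. Then $u^d=(u')^d=1$, and
$$
\gamma(\varphi^{dl})\leq c_{dl}(1)+c_{-dl}(1)<2d\epsilon.
$$
This proves (i).

For (iv), apply (\ref{unit}) with $l$ and $2\epsilon$ in place of $k$ and $\epsilon$. For large $l$, the function $\lambda$ is constant, and the ordered ages $\alpha_l(x')$ are within $3\epsilon$ of the spectrum of $c_0$. By (\ref{small}), they are also within $\epsilon$ of the ordered numbers $\ind_\eta(x')/2$. The last two lists lie in $\frac12\Z$ and $4\epsilon<1/2$, so they are equal.

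Finally, (iv) implies (iii) because $M$ is connected.
\end{proof}

\subsection{Products of spheres and quadrics}
\begin{Lemma}\label{div}
Suppose that $S(s)$ is divisible by $h^d$ for some nonzero $s\in V$. Then $\deg P_\varphi\geq d$.
\end{Lemma}
\begin{proof}
Choose $k\geq1$ with $k\theta\equiv\xi$, where $\xi\in\ft$ and $\|\xi\|<1/2$. By (\ref{small}), we have $m_k(x)=\ind_\xi(x)$ for all $x$.

Write $s=\sum_{x\in I}v_k(x)$, and let $x\in I$ maximize $c_k$. By (\ref{lead}), the monomial $h^{m_k(x)}x$ occurs in $B_kS(s)$. Indeed, the other leading terms involve other fixed points, and all remaining terms have smaller action. Since $B_kS(s)$ is divisible by $h^d$, we get $m_k(x)\geq d$.
\end{proof}

\begin{Theorem}\label{cases}
Suppose that $M=(S^2)^n$ with its monotone product form, or that $M$ is monotone with $N\geq n$. Then every pseudo-rotation of $M$ satisfies the conditions of Theorem \ref{crit}. In particular, it is $\gamma$-rigid.
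\end{Theorem}
\begin{proof}
By the symmetry in Corollary \ref{kos}, it is enough to find a fixed point of index $0$ or $2n$.

Let $z$ generate $H^2(S^2;\F)$. By \cite{W1}, we have $S(1)=1$ and $S(z)=h^2z+1$, so $S(1+z)=h^2z$. The quantum Steenrod square of a product is the tensor product of those of the factors, see \cite{BSWX}. So for $(S^2)^n$,
$$
S\big((1+z)^{\otimes n}\big)=h^{2n}z^{\otimes n}.
$$
Lemma \ref{div} gives a point of index $2n$.

Now let $N\geq n$. Choose $l\geq1$ with $l\theta\equiv\xi$, where $\xi\in\ft$ and $\|\xi\|<1/(2N)$, and put $k=2Nl$. By (\ref{iter}) and (\ref{small}), we have $l\hat\mu(\bar x)\in2w_x(\xi)+\Z$. The same formulas for $k$ then give
$$
\mu(\bar x^k)\equiv n-\ind_\xi(x)\pmod{2N}.
$$
The unit is a nonzero Floer homology class of index $n$, so some $x$ has $\mu(\bar x^k)\equiv n$ modulo $2N$. Its index is a multiple of $2N$ in $[0,2n]$, hence is $0$ or $2n$.
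\end{proof}

The smooth quadric of complex dimension $n\geq2$ has $N=n$. The case $M=\mathbb{CP}^n$ of the theorem is due to \cite{GG1}. By \cite{CS}, a $\gamma$-rigid Hamiltonian diffeomorphism has the strong $C^\infty$ closing property, so this holds for all the maps in Theorem \ref{cases}.

\section{Example: \texorpdfstring{$S^2$}{S2}}\label{example}
We compute the objects above for a rotation of the sphere of area $2$.

\subsection{Ages}
Let $H$ be $\rho$ times the height function with range $[-1,1]$, where $\rho$ is irrational. The two poles have exponents $\pm\rho$ and augmented action $0$. The torus $\bT$ is a circle, and the two ages at a generic $\xi\in\R$ are
$$
\{\xi\}\quad\text{and}\quad 1-\{\xi\}.
$$
Each of them jumps at the integers. The ordered ages are $a_1(\xi)=\dist(\xi,\Z)$ and $a_2(\xi)=1-a_1(\xi)$. They are $1$-Lipschitz, as Theorem \ref{main} requires, and $P_\varphi(y)=1+y^2$.

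\subsection{Doubling}
Here $V=\F[z]/(z^2-1)$. The spectral invariants of the rotation are
$$
c_k(1)=a,\qquad c_k(z)=1-a,\qquad\text{where } a=\dist(k\rho,2\Z).
$$
From the formula for $S$, we get
$$
S^{-1}(1)=1,\qquad S^{-1}(1+h^2z)=z,\qquad S^{-1}(z)=h^{-2}(1+z).
$$
In Proposition \ref{double}, the lifts $1$ and $1+h^2z$ of the unit have values $2a$ and $2-2a$. The constant lift of $z$ has value $2\max(a,1-a)-1$. So
$$
c_{2k}(1)\leq\min(2a,2-2a),\qquad c_{2k}(z)\leq|2a-1|.
$$
The left sides add up to $1$, and so do the right sides. Both inequalities are therefore equalities.

Doubling thus acts on $a$ by the tent map, which indeed sends $\dist(k\rho,2\Z)$ to $\dist(2k\rho,2\Z)$. Its iterates stretch any small interval across many walls while remaining continuous. This is the mechanism used in Proposition \ref{family}.

\end{document}
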